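\documentclass{IEEEtran}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Vol}{Vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Quaternionic point sets breaking the polylogarithmic barrier for repeated distances on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies Leo Moser's problem of how often a prescribed distance can occur among $n$ points on a sphere. Except at right angles, the best known lower bound has order $n\sqrt{\ln n}$, and it has been open whether the maximum is within a polylogarithmic factor of $n$.

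It is shown that the answer is negative for every angle with algebraic cosine, and in particular for unit distances on the unit sphere. The distance can occur $n\exp\big(2.35\sqrt{\ln n/\ln\ln n}\big)$ times for all large $n$. The same bound holds in the hyperbolic plane for a dense set of distances.

The method has a parallel in multiblock space-time coding. The count of equal distances is first reduced to a product of gains over independent blocks. The blocks are then realized as primes in the center of a quaternion division algebra. The non-vanishing determinant property guarantees that assembling them costs only a constant factor, however many blocks are used.
\end{abstract}

\section{Introduction}

It has been known since the work of Erd\H{o}s \cite{Er} that $n$ points in the Euclidean plane can determine many more than $n$ unit distances. Sums of generic unit vectors give order $n\ln n$ pairs, and the square grid gives $n^{1+a/\ln\ln n}$ for some $a>0$. A recent construction of OpenAI, based on class field towers, gives $n^{1+a}$ \cite{Remarks,Sawin}. All of these examples are built by translating one set of unit vectors.

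A sphere has no translations, and much less is known there. Moser conjectured that a fixed distance occurs only $O(n)$ times among $n$ points on a sphere. Erd\H{o}s, Hickerson and Pach \cite{EHP} disproved this by finding order $n\log^* n$ pairs for every angle in $(0,\pi)$. Swanepoel and Valtr \cite{SV} improved the bound to $n\sqrt{\ln n}$. The right angle is exceptional: there the question is one of point-line incidences, and the answer has order $n^{4/3}$ \cite{EHP}. For all other angles, as far as we are aware, it has remained open whether the maximum is $n(\ln n)^{O(1)}$, and even whether it reaches the elementary planar bound $n\ln n$.

We settle both questions for every angle with algebraic cosine. For such an angle we construct $n$ points on the sphere among which it occurs at least
\begin{equation}\label{main}
n\exp\left(\big(\sqrt{8\ln 2}-o(1)\big)\sqrt{\frac{\ln n}{\ln\ln n}}\right)
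\end{equation}
times. This covers unit distances on every sphere of algebraic radius greater than $1/2$. The bound also holds for the distance $r$ in the hyperbolic plane, provided that $\cosh r$ is algebraic and $\sinh r\notin\Q(\cosh r)$.

Our construction shares an ingredient with the work of Luzzi and Vehkalahti \cite{LV} on codes for fading channels. Their lattices are orders in division algebras. A nonzero codeword has an integral, nonzero reduced norm, so it cannot be small at all places at once. Because of this \emph{incompressibility}, performance is governed by a sum over blocks, to which the law of large numbers applies, and by a gap that depends on a discriminant.

Our scheme is similar, with primes in the role of fading blocks. In each block we prescribe the local behavior of a rotation. Incompressibility shows that every combination of local prescriptions is realized by a quaternion which is well conditioned at all infinite places. This forces many of the resulting rotations to send a base point to the same image. A block of size $p$ multiplies the average degree of the distance graph by at most $1+O(p^{-1/2})$, but the total loss is bounded, so these small gains accumulate.

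The result has two limitations. It does not determine the order of the maximum, which may lie anywhere between \eqref{main} and $O(n^{4/3})$ as far as this paper is concerned. It also says nothing about angles with transcendental cosine.

\subsection{Related work}

The closest earlier result is that of \cite{SV}, which holds for all angles and uses rotations about a single axis. The upper bound $O(n^{4/3})$ on the sphere is due to Clarkson, Edelsbrunner, Guibas, Sharir and Welzl \cite{CEGSW}. The history of the problem is described in \cite[Chapter 5]{BMP}. We know of no superpolylogarithmic gain in the hyperbolic plane either.

The planar constructions in \cite{Er,Remarks,Sawin} also multiply gains coming from split primes. They rely on boxes in the translation group, and they do not carry over to a surface of nonzero curvature. Class field towers are central to \cite{Remarks,Sawin} and to \cite{LV}. We keep the center of the algebra fixed instead, for a reason explained in Section \ref{discussion}.

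Several of our tools are classical. Lemma \ref{incompressible} is a form of Hey's argument for the compactness of arithmetic quotients of division algebras (see \cite{Voight}). Rotations coming from integral quaternions were used by Lubotzky, Phillips and Sarnak \cite{LPS} to distribute points on the sphere. The sum that we maximize is a variant of the GCD sums of G\'al \cite{Gal}. Our weights are modeled on Soundararajan's resonator \cite{Sound}, which accounts for the shape of \eqref{main}. Mili\'cevi\'c \cite{Mil} combined resonance with quaternion orders to find large values of eigenfunctions on arithmetic surfaces. What is new here is the realization of such a sum, up to a constant factor, as a count of equal distances.

\subsection{Organization of the paper}

Section \ref{model} describes the geometric model and defines multiblock configurations. Section \ref{criterion} introduces the design criterion and states the existence result, whose proof is deferred. Section \ref{general} gives a lower bound for arbitrary weights, and Section \ref{resonance} chooses the weights and proves \eqref{main}. The algebraic construction is carried out in Section \ref{construction} and specialized to the rationals in Section \ref{rational}. Section \ref{discussion} lists open questions.

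\subsection{Notation}

We write $\ln$ for the natural logarithm and $\norm{\cdot}$ for the Frobenius norm. The absolute norm of an ideal $\mathfrak a$ is $\mathrm N\mathfrak a$. The distance is fixed throughout, and constants and error terms may depend on it.

\section{Multiblock point configurations}\label{model}

\subsection{Geometric model}

For $-1<c<1$, let $X_c$ be the unit sphere in $\R^3$, and let $\langle\cdot,\cdot\rangle$ be the usual inner product. For $c>1$, put $\langle u,v\rangle=u_0v_0-u_1v_1-u_2v_2$, and let
$$
X_c=\{u\in\R^3:\langle u,u\rangle=1,\ u_0>0\}
$$
be the hyperbolic plane.

A \emph{$c$-pair} is an unordered pair of points of $X_c$ with $\langle u,v\rangle=c$. Thus $c$ is the cosine of an angle in the first case, and the hyperbolic cosine of a distance in the second. Unit Euclidean distances on a sphere of radius $\rho>1/2$ correspond to $c=1-1/(2\rho^2)$. We denote by $U_c(n)$ the largest number of $c$-pairs in a set of $n$ points of $X_c$.

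\begin{definition}
A real algebraic number $c>-1$ is \emph{admissible} if $c^2-1$ is not a square in $\Q(c)$.
\end{definition}

Every algebraic $c\in(-1,1)$ is admissible, since $c^2-1<0$. So is every rational $c>1$ whose numerator is even and whose denominator is odd, as one checks modulo $4$. These are dense in $(1,\infty)$.

\subsection{Block configurations}

Let $\PP$ be a set whose elements are called \emph{blocks}. Each block $P$ has an integer \emph{size} $p=p(P)\geq3$. For finite sets $M,M'\subset\PP$, define
\begin{align}
\nu(M)&=\prod_{P\in M}(p+1),\label{nu}\\
E(M,M')&=2^{|M\triangle M'|}\prod_{P\in M\cap M'}(p-3).\label{E}
\end{align}
For a finite family $\FF$ of such sets, write
$$
\nu(\FF)=\sum_{M\in\FF}\nu(M),\qquad E(\FF)=\sum_{M,M'\in\FF}E(M,M').
$$

\begin{definition}\label{config}
A \emph{multiblock configuration} for $c$ with \emph{gap} $C$ assigns a set $V_M\subset X_c$ to each finite $M\subset\PP$, in such a way that
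\begin{enumerate}
\item[a)] $|V_M|\leq C\nu(M)$ for every $M$;
\item[b)] for every finite family $\FF$, the set $\bigcup_{M\in\FF}V_M$ contains at least $E(\FF)/4$ distinct $c$-pairs.
\end{enumerate}
\end{definition}

One should think of $M$ as a squarefree integer, and of $V_M$ as the rational points of the sphere with that denominator. The number of $c$-pairs between $V_M$ and $V_{M'}$ is then governed by the greatest common divisor of $M$ and $M'$.

\section{A design criterion for repeated distances}\label{criterion}

By Definition \ref{config}, we need a family for which $E(\FF)/\nu(\FF)$ is large. It is easier to begin with a weighted version of this ratio, which factors over the blocks.

\subsection{The product gain}

A \emph{weighting} $f$ consists of a finite nonempty set $\PP_0\subset\PP$ and numbers $f_P\in(0,1)$ for $P\in\PP_0$. Given a weighting, sums and products over $P$ run through $\PP_0$. Put $f(M)=\prod_{P\in M}f_P$. Expanding the products gives
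\begin{align}
Z_1&:=\sum_{M\subset\PP_0}f(M)^2\nu(M)=\prod_P\big(1+(p+1)f_P^2\big),\label{Z1}\\
Z_2&:=\sum_{M,M'\subset\PP_0}f(M)f(M')E(M,M')\notag\\
&\phantom{:}=\prod_P\big(1+4f_P+(p-3)f_P^2\big).\label{Z2}
\end{align}

\begin{definition}
The \emph{product gain} of the weighting $f$ is
\begin{equation}\label{gain}
\Gamma(f)=\frac{Z_2}{Z_1}=\prod_P\left(1+\frac{4f_P(1-f_P)}{1+(p+1)f_P^2}\right).
\end{equation}
\end{definition}

\subsection{Configurations with constant gap}

Each factor in \eqref{gain} is at most $1+2/\sqrt{p+1}$. We therefore need many blocks, and we cannot afford to lose a fixed factor in each of them. The following result provides what is required. Its proof is the only algebraic part of the paper, and is given in Section \ref{construction}.

\begin{proposition}\label{existence}
For every admissible $c$ there is a multiblock configuration with finite gap $C=C(c)$ whose blocks satisfy
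\begin{equation}\label{density}
|\{P\in\PP:p\leq t\}|=\Big(\frac12+o(1)\Big)\frac{t}{\ln t}\qquad(t\to\infty).
\end{equation}
\end{proposition}

\section{Achievable degrees for general weightings}\label{general}

We now show that the product gain is achieved by an actual point set, up to a fluctuation term. For a weighting $f$, set $\ell_P=2\ln(1/f_P)$ and
\begin{align*}
\mu&=\sum_P(2f_P+pf_P^2)\,\ell_P,\\
\tau_1^2&=\sum_P(2f_P+pf_P^2)\,\ell_P^2,\qquad
\tau_2^2=4\sum_Pf_P\,\ell_P^2,
\end{align*}
with $\tau_1,\tau_2>0$.

\begin{theorem}\label{weighted}
Suppose that there is a multiblock configuration for $c$ with gap $C$, and let $f$ be a weighting. Then for every $n\geq CZ_1e^{\mu+3\tau_1}$,
$$
U_c(n)\geq\frac{n}{12C}\,\Gamma(f)\,e^{-3\tau_2/2}.
$$
\end{theorem}

\begin{remark}
The ratio $\Gamma(f)$ is a Rayleigh quotient. A large Rayleigh quotient alone does not give a dense subgraph, as a star shows. The term $\tau_2$ measures how unequal the weights at the two ends of a typical pair are.
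\end{remark}

The theorem follows from the next lemma.

\begin{lemma}\label{level}
There is a nonempty family $\FF$ of subsets of $\PP_0$ such that
$$
\nu(\FF)\leq Z_1e^{\mu+3\tau_1},\qquad
\frac{E(\FF)}{\nu(\FF)}\geq\frac23\,\Gamma(f)\,e^{-3\tau_2/2}.
$$
\end{lemma}

\begin{IEEEproof}
Write $\ell(M)=\sum_{P\in M}\ell_P$, so that $f(M)^2=e^{-\ell(M)}$, and put $T=\mu+3\tau_1$. Choose a pair $(M,M')$ at random with probability $f(M)f(M')E(M,M')/Z_2$. By \eqref{E}, the blocks behave independently. A block $P$ lies in neither set, in $M$ only, in $M'$ only, or in both, with probabilities proportional to
$$
1,\qquad 2f_P,\qquad 2f_P,\qquad (p-3)f_P^2.
$$
Hence each of $\ell(M)$ and $\ell(M')$ has mean at most $\mu$ and variance at most $\tau_1^2$. Their difference has mean zero and variance at most $\tau_2^2$. Applying Chebyshev's inequality three times, we find that with probability at least $2/3$,
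\begin{equation}\label{typical}
\ell(M),\ell(M')\leq T,\qquad|\ell(M)-\ell(M')|\leq3\tau_2.
\end{equation}
For a pair satisfying \eqref{typical},
$$
\min\{f(M)^2,f(M')^2\}\geq f(M)f(M')e^{-3\tau_2/2}.
$$

For $0<t\leq1$, consider the family
$$
\FF_t=\big\{M\subset\PP_0:f(M)^2\geq\max(t,e^{-T})\big\}.
$$
It contains the empty set. By \eqref{Z1}, we have $\nu(\FF_t)\leq Z_1e^T$ and $\int_0^1\nu(\FF_t)\,dt\leq Z_1$. On the other hand,
\begin{align*}
&\int_0^1E(\FF_t)\,dt\\
&\quad=\sum_{\ell(M),\ell(M')\leq T}\min\{f(M)^2,f(M')^2\}\,E(M,M')\\
&\quad\geq\frac23\,Z_2\,e^{-3\tau_2/2}.
\end{align*}
Comparing the two integrals shows that some $\FF_t$ has the required ratio.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{weighted}]
Take $\FF$ from Lemma \ref{level}, and let $\Delta=E(\FF)/\nu(\FF)$. The set $V=\bigcup_{M\in\FF}V_M$ has $m\leq C\nu(\FF)\leq n$ points. It contains at least
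$$
\frac{\Delta\nu(\FF)}{4}\geq\frac{\Delta m}{4C}
$$
$c$-pairs, and in particular it is nonempty.

A generic isometry of $X_c$ moves $V$ off any given finite set. We can therefore place $\lfloor n/m\rfloor\geq n/(2m)$ disjoint isometric copies of $V$ in $X_c$. After adding arbitrary points, we have $n$ points and at least $\Delta n/(8C)$ $c$-pairs.
\end{IEEEproof}

\section{Achieving superpolylogarithmic degree}\label{resonance}

With a suitable weighting, the fluctuations $\tau_1$ and $\tau_2$ become negligible as the number of blocks grows. This gives our main result.

\begin{theorem}\label{maintheorem}
Let $c$ be admissible. Then, as $n\to\infty$,
$$
U_c(n)\geq n\exp\left(\big(\sqrt{8\ln2}-o(1)\big)\sqrt{\frac{\ln n}{\ln\ln n}}\right).
$$
\end{theorem}

\begin{IEEEproof}
We use the configuration of Proposition \ref{existence}. Fix $A>2$ and $\eta>0$, and put $\beta=\ln(2-2/A)>0$. Error terms may depend on $A$ and $\eta$. For a large parameter $\lambda$, let $L=\ln\lambda$ and
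$$
\PP_0=\{P:\lambda^2<p\leq\lambda^A\},\qquad f_P=\frac{\lambda}{p\ln(p/\lambda)}.
$$
By \eqref{density} and partial summation,
\begin{align}
S:=\sum_P\frac1{p\ln(p/\lambda)}
&=\Big(\frac12+o(1)\Big)\int_{2L}^{AL}\frac{ds}{s(s-L)}\notag\\
&=\frac{\beta+o(1)}{2L}.\label{S}
\end{align}
Uniformly for $P\in\PP_0$, we have $f_P\leq1/(\lambda L)$, $pf_P^2\leq1/L^2$ and
$$
\ell_P=(2+o(1))\ln(p/\lambda)=O(L).
$$

We first estimate the gain. Since $\sum_Pf_P=\lambda S$, equation \eqref{gain} gives
$$
\ln\Gamma(f)=(4+o(1))\lambda S.
$$
Also $\tau_2^2=O(L^2\lambda S)=O(\lambda L)$, so $\tau_2=o(\lambda S)$.

We next estimate the number of points. We have
$$
\sum_Ppf_P^2\,\ell_P=(2+o(1))\lambda^2S,\qquad\sum_Pf_P\,\ell_P=O(\lambda),
$$
and so $\mu=(2+o(1))\lambda^2S$. Furthermore $\tau_1^2=O(L\mu)=O(\lambda^2)$, and
$$
\ln Z_1\leq\sum_P(p+1)f_P^2\leq\frac{2\lambda^2S}{L}.
$$
It follows that
\begin{equation}\label{size}
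\ln\big(CZ_1e^{\mu+3\tau_1}\big)=(2+o(1))\lambda^2S.
\end{equation}

Given a large $n$, choose
$$
\lambda^2=\frac{\ln n\,\ln\ln n}{2(1+\eta)\beta}.
$$
Then $L=(\frac12+o(1))\ln\ln n$, and \eqref{S} becomes $S=(\beta+o(1))/\ln\ln n$. The right-hand side of \eqref{size} is $(1+o(1))(\ln n)/(1+\eta)$, which is less than $\ln n$. Theorem \ref{weighted} therefore applies, and
\begin{align*}
\ln\frac{U_c(n)}{n}&\geq(4-o(1))\lambda S\\
&=\left(\sqrt{\frac{8\beta}{1+\eta}}-o(1)\right)\sqrt{\frac{\ln n}{\ln\ln n}}.
\end{align*}
Since $A$ can be arbitrarily large and $\eta$ arbitrarily small, the theorem follows.
\end{IEEEproof}

As $\sqrt{8\ln2}=2.354\ldots$, we obtain the following statement about Moser's problem.

\begin{corollary}
Let $\rho>1/2$ be algebraic. For all large $n$, a sphere of radius $\rho$ in $\R^3$ contains $n$ points that determine at least $n\exp\big(2.35\sqrt{\ln n/\ln\ln n}\big)$ unit distances. In particular, the maximum is not $O(n(\ln n)^k)$ for any $k$.
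\end{corollary}

\section{Existence of configurations with constant gap}\label{construction}

It remains to prove Proposition \ref{existence}. We use the following standard facts about a quaternion algebra $\D$ over a number field $K$ and a maximal order $\Lambda\subset\D$ \cite{Voight}.
\begin{itemize}
\item The reduced norm $\nrd(q)=q\bar q$ maps $\Lambda$ into $\OO_K$, and $\Lambda$ is stable under $q\mapsto\bar q$.
\item For all but finitely many primes $P$ of $K$, the completion $\Lambda_P$ is isomorphic to $M_2(\OO_P)$, with $\nrd$ corresponding to the determinant.
\item An element of $\D$ that lies in every $\Lambda_P$ lies in $\Lambda$.
\end{itemize}
We also use the Chebotarev theorem for quadratic extensions: if $\gamma\in K^*$ is not a square, then $\gamma$ is a square modulo $(\frac12+o(1))t/\ln t$ of the primes of norm at most $t$, and a non-square modulo asymptotically as many.

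\subsection{The division algebra}

Let $K=\Q(c)\subset\R$ and $d=[K:\Q]$. For a positive integer $\delta$, let $\D$ be the $K$-algebra with basis $1,x,j,xj$ and relations
$$
x^2=-\delta,\qquad j^2=c^2-1,\qquad xj=-jx.
$$

\begin{lemma}\label{division}
If $c$ is admissible, then $\delta$ can be chosen so that $\D$ is a division algebra. If $|c|<1$, every $\delta$ has this property.
\end{lemma}

\begin{IEEEproof}
If $|c|<1$, then $\D\otimes_K\R$ is Hamilton's algebra. Suppose that $c>1$. Choose an odd prime $Q$ of $K$, unramified over $\Q$, at which $c^2-1$ is a unit and a quadratic non-residue. Let $\delta$ be the rational prime below $Q$. Then $-\delta$ has valuation one, so it is not a norm from the unramified quadratic extension $K_Q(\sqrt{c^2-1})$. Hence $\D\otimes_KK_Q$ is a division algebra, and so is $\D$.
\end{IEEEproof}

Fix such a $\delta$, and put $y=cx+xj$. A direct computation gives
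\begin{equation}\label{xy}
x^2=y^2=-\delta,\qquad xy+yx=-2\delta c.
\end{equation}
Since $j=x^{-1}y-c$, the elements $x$ and $y$ generate $\D$ over $K$.

On the space $\D^0$ spanned by $x,j,xj$, consider the bilinear form
$$
\langle u,v\rangle=-\frac{uv+vu}{2\delta}.
$$
This basis is orthogonal, with diagonal values $1$, $(1-c^2)/\delta$ and $1-c^2$. We may therefore identify $\D^0\otimes_K\R$ isometrically with the space $\R^3$ of Section \ref{model}. Conjugation by a nonzero $q\in\D$ preserves $\D^0$ and the form. By \eqref{xy}, the vectors $u=qxq^{-1}$ and $v=qyq^{-1}$ satisfy
\begin{equation}\label{pair}
\langle u,u\rangle=\langle v,v\rangle=1,\qquad\langle u,v\rangle=c.
\end{equation}
Our task is to find many elements $q$ that give different pairs $(u,v)$ but few different points.

\subsection{Blocks and ideal lattices}

Fix a maximal order $\Lambda\subset\D$. Extend each of the $d$ embeddings $\iota:K\to\C$ to a ring embedding $\iota:\D\to M_2(\C)$, so that $\det\iota(q)=\iota(\nrd q)$. The function $\max_\iota\norm{\iota(q)}$ extends to a norm on the $4d$-dimensional real space $\D\otimes_\Q\R$, in which $\Lambda$ is a lattice. Normalize Lebesgue measure so that the unit ball has volume $2^{4d}$. With $\Vol(\Lambda)$ denoting the covolume, put
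$$
B=\max\{1,\Vol(\Lambda)^{1/2}\},\qquad b=\lfloor B\rfloor!\,.
$$
Let $a$ be a positive integer such that $ax,ay\in\Lambda$.

We take $\PP$ to be the set of primes $P$ of $K$ such that $P\nmid2ab\delta$, the number $c^2-1$ is a unit at $P$, $\Lambda_P\cong M_2(\OO_P)$, and $-\delta$ is a square modulo $P$. The size of $P$ is $p=\mathrm NP$. The first three conditions exclude only finitely many primes. Since $K\subset\R$, the number $-\delta$ is not a square in $K$, and \eqref{density} follows.

For each $P\in\PP$ we fix an isomorphism $\Lambda_P\cong M_2(\OO_P)$. Elements of $\Lambda_P$, including $x$ and $y$, then act on the plane $(\OO_K/P)^2$. A \emph{line} will mean one of the $p+1$ one-dimensional subspaces of this plane.

\begin{lemma}\label{four}
For $P\in\PP$, each of $x$ and $y$ has exactly two eigenlines modulo $P$, and these four lines are distinct.
\end{lemma}

\begin{IEEEproof}
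Both elements have trace zero and determinant $\delta$. Their eigenvalues modulo $P$ are therefore the two distinct square roots of $-\delta$. On a common eigenvector, $xy+yx$ would act as $\pm2\delta$. By \eqref{xy}, this would give $c\equiv\pm1\pmod P$, which is excluded.
\end{IEEEproof}

\begin{definition}
A \emph{pattern} $\xi$ consists of a finite set $N\subset\PP$, called its \emph{support}, and a line $\xi_P$ for each $P\in N$. Its \emph{ideal lattice} is
$$
I_\xi=\{q\in\Lambda:q\,\xi_P=0\text{ for all }P\in N\}.
$$
We write $\mathfrak n_\xi=\prod_{P\in N}P$.
\end{definition}

The matrices that annihilate a given line form a subspace of codimension two. By the Chinese remainder theorem, $[\Lambda:I_\xi]=(\mathrm N\mathfrak n_\xi)^2$. Moreover, $\nrd(q)\in\mathfrak n_\xi$ for every $q\in I_\xi$.

The next lemma is the incompressibility property. Its constants do not depend on the pattern or on the number of blocks.

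\begin{lemma}\label{incompressible}
For every pattern $\xi$ there is a nonzero $q_\xi\in I_\xi$ such that
\begin{enumerate}
\item[a)] $\nrd(q_\xi)\OO_K=\mathfrak n_\xi\mathfrak b$ for an integral ideal $\mathfrak b$ dividing $b\OO_K$;
\item[b)] $\Vert\iota(q_\xi zq_\xi^{-1})\Vert\leq B\norm{\iota(z)}$ for all $z\in\D$ and all $\iota$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
Define $R>0$ by $R^{2d}=B\,\mathrm N\mathfrak n_\xi$. The closed ball of radius $R$ has volume $2^{4d}R^{4d}\geq2^{4d}\Vol(I_\xi)$. By Minkowski's theorem, it contains a nonzero $q\in I_\xi$. Hadamard's inequality gives $|\det\iota(q)|\leq R^2$ for each $\iota$. As $\D$ is a division algebra, $\nrd(q)$ is a nonzero element of $\mathfrak n_\xi$. Consequently,
\begin{equation}\label{nvd}
\mathrm N\mathfrak n_\xi\leq\prod_\iota|\det\iota(q)|\leq R^{2d}=B\,\mathrm N\mathfrak n_\xi.
\end{equation}
Thus $\mathfrak b=\nrd(q)\mathfrak n_\xi^{-1}$ is an integral ideal of norm at most $B$. It contains its norm, which divides $b$. This proves a).

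The numbers $|\det\iota(q)|/R^2$ are at most $1$, and by \eqref{nvd} their product is at least $1/B$. Hence each of them is at least $1/B$. A $2\times2$ matrix and its adjugate have the same Frobenius norm, so
$$
\norm{\iota(q)}\,\Vert\iota(q)^{-1}\Vert=\frac{\norm{\iota(q)}^2}{|\det\iota(q)|}\leq B.
$$
This proves b).
\end{IEEEproof}

Fix one element $q_\xi$ for each pattern. No prime of $\PP$ divides $b$. Therefore, at a prime $P\in\PP$ outside the support, $q_\xi$ is a unit of $\Lambda_P$. At a prime in the support, $\nrd(q_\xi)$ has valuation one, so the reduction of $q_\xi$ has rank one and kernel $\xi_P$. Put
$$
u_\xi=q_\xi xq_\xi^{-1},\qquad v_\xi=q_\xi yq_\xi^{-1}.
$$

\subsection{Counting pairs and points}

\begin{lemma}\label{injective}
Different patterns give different ordered pairs $(u_\xi,v_\xi)$.
\end{lemma}

\begin{IEEEproof}
Suppose that $\xi$ and $\xi'$ give the same pair. Then $q_\xi^{-1}q_{\xi'}$ commutes with $x$ and $y$, so $q_{\xi'}=\alpha q_\xi$ for some $\alpha\in K^*$. At each $P\in\PP$, both reduced norms have valuation $0$ or $1$, and their ratio is $\alpha^2$. Hence $\alpha$ is a unit at $P$. The two patterns therefore have the same support and the same lines.
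\end{IEEEproof}

For a pattern $\xi$ with support $N$, define
$$
M_x(\xi)=\{P\in N:\xi_P\text{ is not an eigenline of }x\},
$$
and define $M_y(\xi)$ in the same way. The next lemma shows that the blocks outside $M_x(\xi)$, however numerous, create only a bounded number of possibilities for $u_\xi$.

\begin{lemma}\label{points}
There is a constant $C$ such that, for every finite $M\subset\PP$,
$$
|\{u_\xi:M_x(\xi)=M\}|+|\{v_\xi:M_y(\xi)=M\}|\leq C\nu(M).
$$
\end{lemma}

\begin{IEEEproof}
Let $\xi$ have support $N$ and satisfy $M_x(\xi)=M$. Write $q=q_\xi$. For $P\in M$, let $\zeta_P$ be the image of $q$ modulo $P$. These lines form a pattern $\zeta$ with support $M$. Put
$$
g=q_\zeta q,\qquad z=gxg^{-1}=q_\zeta u_\xi q_\zeta^{-1}.
$$
We claim that $ab^2z\in\Lambda$, and we check this at each prime $P$ of $K$.

\emph{Case $P\in M$.} Modulo $P$, the element $q_\zeta$ annihilates the image of $q$. Hence $g=\pi h$, where $\pi$ is a uniformizer and $h\in M_2(\OO_P)$. Since $\nrd(g)$ has valuation two, $h$ is invertible over $\OO_P$. Thus $z=hxh^{-1}\in\Lambda_P$.

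\emph{Case $P\in N\setminus M$.} Modulo $P$, the adjugate $\adj(q)$ has rank one and satisfies $q\adj(q)=0$, so its image is $\xi_P$. This line is preserved by $x$ and annihilated by $q$. Therefore $qx\adj(q)\equiv0\pmod P$. Dividing by $\nrd(q)$, which has valuation one, gives $u_\xi\in\Lambda_P$. As $q_\zeta$ is a unit of $\Lambda_P$, we get $z\in\Lambda_P$.

\emph{Case $P\notin N$.} By Lemma \ref{incompressible} a), the number $b^2/\nrd(g)$ is integral at $P$. Hence
$$
ab^2z=\frac{b^2}{\nrd(g)}\,g\,(ax)\,\bar g\in\Lambda_P.
$$

This proves the claim. Applying Lemma \ref{incompressible} b) twice, we also have $\norm{\iota(z)}\leq B^2\norm{\iota(x)}$ for all $\iota$. Thus $z$ lies in the intersection of the fixed lattice $(ab^2)^{-1}\Lambda$ with a fixed bounded set. This intersection is a finite set $W$, independent of $M$ and $\xi$.

The point $u_\xi=q_\zeta^{-1}zq_\zeta$ is determined by $z\in W$ and by $\zeta$. There are exactly $\nu(M)$ patterns with support $M$, so $u_\xi$ takes at most $|W|\nu(M)$ values. The same argument applies with $y$ in place of $x$.
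\end{IEEEproof}

\begin{IEEEproof}[Proof of Proposition \ref{existence}]
For a vector $u$ with $\langle u,u\rangle=1$, put $[u]=u$ in the spherical case. In the hyperbolic case, let $[u]$ be whichever of $\pm u$ lies in $X_c$. Define
$$
V_M=\{[u_\xi]:M_x(\xi)=M\}\cup\{[v_\xi]:M_y(\xi)=M\}.
$$
Condition a) of Definition \ref{config} follows from Lemma \ref{points}.

To prove b), we count the patterns with $M_x(\xi)=M$ and $M_y(\xi)=M'$. By Lemma \ref{four}, their support is $M\cup M'$. At a prime in $M\cap M'$, the line must avoid the four eigenlines, which leaves $p-3$ choices. At a prime in $M\setminus M'$ it must be one of the two eigenlines of $y$, and at a prime in $M'\setminus M$ one of the two eigenlines of $x$. The number of such patterns is therefore $E(M,M')$.

By \eqref{pair}, each of them gives a $c$-pair $\{[u_\xi],[v_\xi]\}$ in $V_M\cup V_{M'}$. In the hyperbolic case this uses the fact that $u_\xi$ and $v_\xi$ lie on the same sheet, because $c>0$. A given $c$-pair $\{u,v\}$ can arise only from the ordered pairs $\pm(u,v)$ and $\pm(v,u)$. By Lemma \ref{injective}, it arises from at most four patterns in total. Summing over $M,M'\in\FF$ gives b). The count \eqref{density} was established above.
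\end{IEEEproof}

\section{Corollaries for rational points}\label{rational}

The construction is most concrete when $\D$ is the algebra of Hamilton quaternions over $\Q$, with basis $1,\mathbf i,\mathbf j,\mathbf k$. Conjugation by $q_\xi$ is then a rotation with a rational matrix.

\begin{corollary}
Suppose that $c\in(-1,1)$ is the inner product of two rational points of the unit sphere. Then the bound of Theorem \ref{maintheorem} is attained by sets of rational points.
\end{corollary}

\begin{IEEEproof}
View the two points as pure quaternions $x$ and $y$. They satisfy \eqref{xy} with $\delta=1$, so they identify $\D$ with the rational Hamilton quaternions. All the points $u_\xi$ and $v_\xi$ are then rational. Rational rotations are dense in $SO(3)$, so the copies and the extra points in the proof of Theorem \ref{weighted} can be taken rational too.
\end{IEEEproof}

For unit distances on the unit sphere we have $c=1/2$, and we can take $\delta=2$, $x=\mathbf i+\mathbf j$ and $y=\mathbf i+\mathbf k$. The points then lie in $2^{-1/2}\Q^3$. With finitely many exceptions, the blocks are the primes congruent to $1$ or $3$ modulo $8$. Adding the center of the sphere gives a consequence in three dimensions.

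\begin{corollary}
For all large $n$ there are $n$ points in $\R^3$ such that one of them is a vertex of at least $n\exp\big(2.35\sqrt{\ln n/\ln\ln n}\big)$ unit equilateral triangles spanned by the set.
\end{corollary}

\section{Discussion and open questions}\label{discussion}

We have shown that on the sphere, at every angle with algebraic cosine, the average degree of a distance graph can exceed every power of $\ln n$. The choice of the angle affects only the gap, and so the constant $\sqrt{8\ln2}$ is the same for all of them. Three questions remain.

The main one is whether $U_c(n)=n^{1+o(1)}$ for $c\neq0$. In view of \cite{LV} and \cite{Remarks}, it is tempting to let the center of $\D$ run through a class field tower. In the Euclidean plane this works because each split prime contributes a fixed factor. In \eqref{gain}, a prime of norm $p$ contributes only $O(p^{-1/2})$ to the logarithm of the gain. Under the generalized Riemann hypothesis, such a prime accounts asymptotically for at least $\ln p/(\sqrt p-1)$ in the logarithm of the square root of the discriminant \cite{TV}. This suggests that a tower costs more than it gains. It is only a heuristic about the method, and we have proved no upper bound.

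The second question concerns transcendental $c$. The center $\Q(c)$ is then a function field with infinite residue fields, and we have no substitute for Lemma \ref{incompressible}. We do not know how to improve on \cite{SV} in that case.

Finally, we have excluded the algebraic numbers $c>1$ for which $c^2-1$ is a square in $\Q(c)$. For these the algebra $\D$ is a matrix algebra, and a short element of $I_\xi$ may be singular. We expect Theorem \ref{maintheorem} to remain true. A proof along the present lines would have to show that the conclusion of Lemma \ref{incompressible} holds for enough patterns.

\end{document}
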